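\documentclass[a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\vv}{\textup{\textsf{v}}}
\newcommand{\e}{\textup{\textsf{e}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ov}{\overline}

\title{The choosability of $H$-minor-free graphs for sparse $H$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a graph $H$, let $f_\ell(H)$ be the largest list chromatic number of an $H$-minor-free graph. Fischer and Steiner proved that $f_\ell(H)\ge(2-\eps)n$ for almost every graph $H$ with $n$ vertices and $\lceil C(\eps)n\log n\rceil$ edges. We remove the logarithm from their theorem and prove a matching upper bound.
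\begin{itemize}
\item For fixed $c>0$, every graph $H$ with $n$ vertices and at most $n^{2-c}$ edges satisfies $f_\ell(H)\le(2+o(1))n$.
\item For every $\eps>0$ there is $\delta>0$ such that $f_\ell(H)\ge(2-\eps)n$ for every large $n$-vertex graph $H$ in which any two disjoint sets of at least $\delta n$ vertices are joined by an edge.
\end{itemize}
Consequently $f_\ell(H)=(2+o(1))n$ for almost every graph $H$ with $n$ vertices and $m$ edges, whenever $m/n\to\infty$ and $m\le n^{2-c}$.
\end{abstract}

\section{Introduction}
Graphs in this paper are finite and simple. A graph $H$ is a \emph{minor} of $G$ if it arises from $G$ by deleting vertices and edges and contracting edges. We write $f_\chi(H)$ and $f_\ell(H)$ for the largest chromatic number and the largest list chromatic number of a graph with no $H$-minor.

Hadwiger~\cite{hadwiger} conjectured that $f_\chi(K_t)=t-1$. In 2026, Norin and Steiner~\cite{NS} proved that $f_\chi(K_t)=O(t)$, and OpenAI~\cite{OAI1} disproved the conjecture itself. It is now known that $f_\chi(K_t)\le3(t-1)$; see~\cite{good}, which also reports a slightly stronger bound obtained independently by Norin. For fractional coloring, the bound $2(t-1)$ goes back to Reed and Seymour~\cite{RS}.

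\subsection*{List coloring $H$-minor-free graphs}
Bar\'at, Joret and Wood~\cite{BJW} showed that $f_\ell(K_t)\ge\frac43t-O(1)$, and Steiner~\cite{steiner} raised this to $(2-o(1))t$. In the other direction, OpenAI~\cite{OAI2} proved that $f_\ell(K_t)=O(t)$. Gu and Xu~\cite{GX} gave a shorter proof, and Postle and Wood~\cite{PW} obtained the explicit bound $219(t-1)$. Since $f_\ell(H)\le f_\ell(K_{\vv(H)})$, these upper bounds hold for every $H$.

Fischer and Steiner~\cite{FS} extended the lower bound to graphs $H$ that are far from complete. They proved that $f_\ell(H)\ge(1-o(1))(\vv(H)+\kappa(H))$, where $\kappa(H)$ is the connectivity. They also proved that $f_\ell(H)\ge(2-\eps)n$ for almost every $H$ with $n$ vertices and $\lceil C(\eps)n\log n\rceil$ edges. In contrast, Norin and Turcotte~\cite{NT} showed that $f_\ell(H)=\vv(H)-1$ for large bipartite graphs $H$ of bounded degree from a class with strongly sublinear separators. Their proof bounds the degeneracy. That approach is not available for typical sparse graphs: by a result of Norin, Reed, Thomason and Wood~\cite{NRTW}, for almost every $n$-vertex graph $H$ of large average degree $d$ there are $H$-minor-free graphs of degeneracy $\Omega(n\sqrt{\log d})$.

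\subsection*{Our contribution}
Our main result shows that the constant $2$ in the second theorem of Fischer and Steiner is the right one.

\begin{theorem}\label{thm:upper}
For all $\eps,c>0$ there is $n_0$ such that every graph $H$ with $n\ge n_0$ vertices and at most $n^{2-c}$ edges satisfies $f_\ell(H)\le(2+\eps)n$.
\end{theorem}

We also show that their lower bound needs only a linear number of edges. An $n$-vertex graph is \emph{$\delta$-joined} if there is an edge between any two disjoint sets of at least $\delta n$ vertices.

\begin{theorem}\label{thm:lower}
For every $\eps>0$ there are $\delta>0$ and $n_0$ such that every $\delta$-joined graph $H$ with $n\ge n_0$ vertices satisfies $f_\ell(H)\ge(2-\eps)n$.
\end{theorem}

There are $\delta$-joined graphs of bounded degree, for instance good spectral expanders. So no constant below $2$ works in Theorem~\ref{thm:upper} for all bounded-degree classes. For random graphs, the two theorems determine the asymptotic value.

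\begin{corollary}\label{cor:random}
Let $H$ be a uniformly random graph with $n$ vertices and $m$ edges.
\begin{enumerate}[(i)]
\item For every $\eps>0$ there is $C$ such that if $m\ge Cn$, then w.h.p.\ $f_\ell(H)\ge(2-\eps)n$.
\item If $m/n\to\infty$ and $m\le n^{2-c}$ for a fixed $c>0$, then w.h.p.\ $f_\ell(H)=(2+o(1))n$.
\end{enumerate}
\end{corollary}
\begin{proof}
Two given disjoint sets of size at least $\delta n$ have no edge between them with probability at most $e^{-2\delta^2m}$, and there are at most $3^n$ such pairs. Hence $H$ is w.h.p.\ $\delta$-joined when $m\ge n/\delta^2$. Now apply Theorems~\ref{thm:lower} and~\ref{thm:upper}.
\end{proof}

We deduce Theorem~\ref{thm:upper} from a statement that does not mention $H$.

\begin{theorem}\label{thm:near}
Let $\eps,c>0$ and let $t$ be sufficiently large. Every graph that is not $\lceil(2+\eps)t\rceil$-choosable has a minor with $t$ vertices and at most $t^{1+c}$ non-adjacent pairs.
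\end{theorem}

We were not able to eliminate these few non-adjacent pairs. For dense $H$ our method gives only $f_\ell(H)\le(4+o(1))\vv(H)$, and we leave the following question open.

\begin{problem}
Is $f_\ell(K_t)=(2+o(1))t$?
\end{problem}

To prove Theorem~\ref{thm:near}, we find a set $S$ of $t^{1+o(1)}$ vertices to which every coloring of the remaining graph extends. This follows the use of islands by Dvo\v r\'ak and Norin~\cite{DN} and the reductions to small graphs in~\cite{NP,DP}. We color $S$ by rounding a fractional coloring, as Norin and Steiner~\cite{NS} do for small graphs, and we build that coloring from the ``eggs'' of Reed and Seymour~\cite{RS}. Precolored neighbors can cost a vertex almost $t$ colors, and the Reed--Seymour argument costs $2t$. The main point is that these costs need not add up. We choose $S$ so that its neighbors can be completed to a clique minor outside $S$, and we use the branch sets of this minor as the first eggs.

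\subsection*{Organization of the paper}
Section~\ref{sec:prob} contains the probabilistic tools for the upper bound. Section~\ref{sec:lower}, which is independent of the other sections, proves Theorem~\ref{thm:lower}. Section~\ref{sec:color} defines reducible sets and shows how to color them, and Section~\ref{sec:find} shows that they exist. Section~\ref{sec:final} deduces Theorems~\ref{thm:near} and~\ref{thm:upper}.

\subsection*{Notation and terminology}
We write $\vv(G)$ and $\e(G)$ for the numbers of vertices and edges, $\e(A,B)$ for the number of edges between disjoint sets $A,B$, and $N(A)$ for the set of vertices outside $A$ with a neighbor in $A$. A vertex set is \emph{connected} if it induces a connected subgraph. Two sets \emph{touch} if they intersect or are joined by an edge. A \emph{clique model} is a family of disjoint, pairwise touching connected sets. For a clique model $\mc A$ and a vertex $v$ outside it, $d_{\mc A}(v)$ is the number of members of $\mc A$ containing a neighbor of $v$. A \emph{separation} of $F$ is a pair $(A_1,A_2)$ with union $V(F)$ and no edge between $A_1\setminus A_2$ and $A_2\setminus A_1$; its \emph{order} is $|A_1\cap A_2|$. A \emph{$p$-sample} of a set contains each element independently with probability $p$.

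In Sections~\ref{sec:prob}, \ref{sec:color} and~\ref{sec:find}, the constants $\eps,c>0$ are fixed and sufficiently small, and $t$ is sufficiently large. All $o(\cdot)$ terms refer to $t\to\infty$ and are uniform in the graphs involved. We put $\lambda=\log t$ and $\Lambda_*=e^{\sqrt\lambda}$. A set or graph is \emph{small} if it has at most $t\Lambda_*=t^{1+o(1)}$ elements or vertices. A \emph{near-clique} is a graph with $t$ vertices and at most $t^{1+c}$ non-adjacent pairs.

\section{Probabilistic lemmas}\label{sec:prob}
Our first lemma plays the role of the nibble theorems of Pippenger and Kahn~\cite{kahn}. We need it for sets of unbounded size and with prescribed distributions, so we give a direct proof.

\begin{definition}
Let $\eta\ge\lambda/t$. A random set $X$ is \emph{$(r,\eta)$-dispersed} if $|X|\le r$ always and $\PP(Q\subseteq X)\le\frac\lambda t\,\eta^{|Q|-1}$ for every non-empty set $Q$.
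\end{definition}

\begin{lemma}\label{lem:couple}
Let $V$ be small and $r\eta\le t^{-c/10}$. For $i\in[m]$ let $X_i$ be an $(r,\eta)$-dispersed random subset of a set $V_i\subseteq V$. Suppose that $\sum_i|V_i|\le3t|V|$ and $\sum_i\PP(v\in X_i)\le1$ for all $v$. Then $X_1,\dots,X_m$ can be coupled so that $\EE|\bigcup_iX_i|\ge\sum_i\EE|X_i|-o(t)$.
\end{lemma}
\begin{proof}
Put $\delta=t^{-c/40}$ and $x_i(v)=\PP(v\in X_i)$. Replacing each $X_i$ by $\emptyset$ with probability $2\delta$ changes $\sum_i\EE|X_i|$ by $o(t)$, so we may assume $\sum_ix_i(v)\le1-2\delta$. For $0\le i\le m$, let $U_i$ contain each $v\in V$ independently with probability $p_i(v)=\delta+\sum_{j\le i}x_j(v)$.

Fix $i\ge1$. Let $U$ contain each $v$ independently with probability $q(v)=p_{i-1}(v)/(1-x_i(v))$, which lies in $[\delta,1-\delta]$. Let $X^*$ contain each $v$ independently with probability $x_i(v)$. Take $U$ independent of $X_i$ and $X^*$. Then $U\setminus X^*$ has the law of $U_{i-1}$, and $U\cup X^*$ has the law of $U_i$. We compare $X_i$ with $X^*$, and for this only the coordinates in $V_i$ matter.

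Let $f$ be a function of subsets of $V_i$ that is $1$-Lipschitz in the Hamming distance. Expand it as $\sum_Q\hat f(Q)\phi_Q$ in the orthonormal basis
\[\phi_Q(A)=\prod_{v\in Q}\frac{\mathbf 1_{v\in A}-q(v)}{\sqrt{q(v)(1-q(v))}}.\]
The Efron--Stein inequality gives $\sum_{Q\ne\emptyset}\hat f(Q)^2\le|V_i|$. For $X\in\{X_i,X^*\}$, conditioning on $X$ shows that $\EE\phi_Q(U\cup X)=c_Q\,\PP(Q\subseteq X)$, where $c_Q$ does not depend on $X$ and $c_Q^2\le\delta^{-|Q|}$. The same holds for $U\setminus X$, with other constants $c_Q$. The two choices of $X$ agree on the terms with $|Q|\le1$. Both satisfy
\[\sum_{|Q|\ge2}\delta^{-|Q|}\PP(Q\subseteq X)^2\le\sum_{j\ge2}\delta^{-j}\cdot\frac\lambda t\eta^{j-1}\cdot r^{j-1}\EE|X_i|\le\frac{2\lambda r\eta}{t\delta^2}\,\EE|X_i|.\]
By Cauchy--Schwarz, replacing $X^*$ by $X_i$ changes each of $\EE f(U\cup X^*)$ and $\EE f(U\setminus X^*)$ by at most $\epsilon_i:=3\delta^{-1}(\lambda r\eta|V_i|\,\EE|X_i|/t)^{1/2}$.

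By Kantorovich--Rubinstein duality, $(U,X_i)$ can be coupled with $U_{i-1}$ and $U_i$ so that $U\setminus X_i$ is at expected distance at most $\epsilon_i$ from $U_{i-1}$, and $U\cup X_i$ is at expected distance at most $\epsilon_i$ from $U_i$. Then $\EE|U_i\setminus(U_{i-1}\cup X_i)|\le2\epsilon_i$. Gluing these couplings along $U_1,\dots,U_{m-1}$ gives
\[\EE\Big|\bigcup_iX_i\Big|\ge\EE|U_m|-\EE|U_0|-2\sum_i\epsilon_i=\sum_i\EE|X_i|-2\sum_i\epsilon_i.\]
Finally, $\sum_i\epsilon_i\le6\delta^{-1}\sqrt{\lambda r\eta}\,|V|=o(t)$ by Cauchy--Schwarz.
\end{proof}

A graph with at least two vertices is \emph{$D$-dense} if $\e(A,B)\ge D\min\{|A|,|B|\}$ for every partition $(A,B)$ of its vertex set. By repeatedly splitting along a violating partition, any $N$-vertex graph can be divided into single vertices and $D$-dense parts with at most $DN\log_2N$ edges between the parts. This is because each vertex lies on the smaller side at most $\log_2N$ times. The next lemma is in the spirit of~\cite{CGK}.

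\begin{lemma}\label{lem:sample}
Let $\lambda\le\Lambda\le t^{0.01}$ and let $F$ be a $(t/\Lambda)$-dense graph with at most $t\Lambda$ vertices. If $\Lambda^{10}/t\le p\le1$, then a $p$-sample of $V(F)$ is connected and dominating with probability at least $1-t^{-10}$.
\end{lemma}
\begin{proof}
Expose $\lfloor5\Lambda^5\rfloor$ independent samples of density $\Lambda^5/(5t)$. We grow a connected set, starting from any vertex of the first sample. Let $X$ be the set it dominates and let $Y=V(F)\setminus X\ne\emptyset$. As $|X|\ge t/\Lambda$, we have $\e(X,Y)\ge t|Y|/\Lambda^3$. So at least $t/(2\Lambda^3)$ vertices of $X$ have at least $|Y|/(2\Lambda^4)$ neighbors in $Y$. The next sample misses all of them with probability at most $e^{-\Lambda^2/10}$. Otherwise we add one, and $|Y|$ shrinks by a factor $1-1/(2\Lambda^4)$. We therefore reach a connected dominating set before the samples run out. Every superset of it is connected and dominating.
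\end{proof}

Give every vertex \emph{capacity} $1$ and every edge capacity $\gamma:=t^{-0.9}$. For a set $Z$ of vertices and edges, $\|Z\|$ is its total capacity and $Z_V$ is its set of vertices. A \emph{flow} from $A$ to $B$ is a non-negative weighting of paths from $A$ to $B$, single vertices included, that respects the capacities. Its maximum value equals the minimum of $\|Z\|$ over the \emph{cuts} $Z$ that meet all these paths.

\begin{definition}
Let $s\ge1$. A random vertex set $X$ is \emph{$s$-spread} if $|X|\le st^{0.02}$ always and $\PP(Q\subseteq X)\le(st^{-0.85})^{|Q|}$ for all $Q$. Its \emph{load} is $\max_v\PP(v\in X)$.
\end{definition}

Mixtures of $s$-spread sets are $s$-spread. Conditioning on an event of probability $p$ replaces $s$ by $s/p$. If $X$ is $s$-spread and $X'$ is $s'$-spread conditionally on everything drawn before it, then $X\cup X'$ is $(s+s')$-spread.

\begin{lemma}\label{lem:flow}
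Consider a flow of value $\omega$ from $A$ to $B$ in a small graph.
\begin{enumerate}[(a)]
\item If $\omega\ge t/\lambda$, there is a flow from $A$ to $B$ of value $(1-o(1))\omega$ such that a path drawn proportionally to its weight is $1$-spread. In particular, this random path has load at most $2/\omega$.
\item Suppose that the paths meet $A$ only in their first vertex, and that every vertex of $A'\subseteq A$ emits flow at least $\theta$, a positive constant. Then for all but $o(t)$ vertices $x\in A'$ there is a random path $P_x$ from $x$ to $B$ such that $P_x-x$ is $1$-spread and $\sum_x\PP(v\in P_x-x)\le2/\theta$ for all $v$. These paths use only vertices used by the flow.
\end{enumerate}
\end{lemma}
\begin{proof}
Direct the paths and cancel directed cycles. Decompose the resulting acyclic flow by the random walk that starts, moves and stops with probabilities proportional to the flow. Call a path \emph{regular} if it has at most $t^{0.02}$ vertices and each of them carries flow at least $t^{-0.02}$. The irregular paths have total weight at most $2t^{0.98}\Lambda_*$.

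From a vertex carrying flow at least $t^{-0.02}$, the walk moves to any given vertex with probability at most $t^{-0.88}$. In~(a), the first vertex obeys the same bound. Summing over the possible positions of the vertices of $Q$, the walk is regular and contains $Q$ with probability at most $t^{-0.86|Q|}$. For~(a), keep the regular paths. For~(b), discard the $o(t)$ vertices $x$ from which the walk is irregular with probability above $1/2$, and condition the other walks on being regular.
\end{proof}

\begin{corollary}\label{cor:pack}
Let $t/\lambda\le\omega\le2t$. Let $X$ be a $t^{0.01}$-spread random connected set of load at most $1/\omega$ in a small graph, and suppose that any two outcomes of $X$ touch. Then some $\omega-o(t)$ outcomes of $X$ form a clique model.
\end{corollary}
\begin{proof}
The set $X$ is $(t^{0.03},t^{-1/2})$-dispersed. Apply Lemma~\ref{lem:couple} to $\lfloor\omega\rfloor$ copies of $X$, and discard every copy that meets an earlier one.
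\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}
We use the construction of~\cite{steiner,FS} with one change. The non-edges form a blow-up of a random graph of bounded size, a device also used in~\cite{NRTW}. The following lemma is from~\cite[Section~3]{FS} and develops an idea of~\cite{BJW}.

\begin{lemma}\label{lem:paste}
Let $F$ be a graph partitioned into two cliques $A,B$, in which every vertex of $B$ has at most $d$ non-neighbors in $A$. The graph obtained from $(|A|+|B|-1)^{|A|}$ disjoint copies of $F$ by identifying their copies of $A$ has list chromatic number at least $|A|+|B|-d$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Assume $\eps<1$ and put $\rho=\eps/20$. For a large constant $M$ there is a bipartite graph $\Gamma$ with two sides of size $M$, maximum degree at most $\rho M$, and the following property. Given $\lceil\rho^2M\rceil$ disjoint non-empty sets of size at most $1/\rho$ on each side, some two of them are completely joined. Indeed, a random bipartite graph with edge probability $\rho/2$ satisfies the degree bound w.h.p., and it fails the property with probability at most $(M+1)^{2M}(1-(\rho/2)^{1/\rho^2})^{\rho^4M^2}=o(1)$.

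Put $\delta=\rho2^{-M}$. Replace each vertex of $\Gamma$ by a \emph{part} of $\lfloor(1-5\rho)n/M\rfloor$ vertices. Let $F$ be the complement of this blow-up, with cliques $A$ and $B$. Lemma~\ref{lem:paste} gives a graph $G$ with $\chi_\ell(G)\ge(2-11\rho)n-2M\ge(2-\eps)n$.

Suppose that $G$ contains a $\delta$-joined $n$-vertex graph $H$ as a minor. At least $5\rho n$ branch sets avoid $A$, and each of these lies in a single copy of $B$. There are no edges between different copies. If every copy contained fewer than $\delta n$ of these branch sets, we could divide the copies into two groups containing at least $\delta n$ each, which is impossible. So some copy $B_1$ contains at least $\delta n$ of them, and the other copies together contain fewer than $\delta n$.

It follows that at least $4\rho n$ branch sets meet $A$ and avoid $B_1$, and at least $4\rho n$ lie in $B_1$. The \emph{type} of such a branch set is the set of parts of $A$, respectively $B_1$, that it meets. On each side, at most $\rho n$ branch sets have a type of size above $1/\rho$, and at most $\rho n$ have a type that occurs fewer than $\delta n$ times. Discard these. Each remaining type intersects the types of at most $n/(\rho M)$ branch sets. So we can greedily choose at least $2\rho^2M$ disjoint remaining types on each side. Two of them are completely joined in $\Gamma$. The branch sets of these two types correspond to disjoint sets of at least $\delta n$ vertices of $H$ with no edge between them, a contradiction.
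\end{proof}

\section{Coloring a reducible set}\label{sec:color}
Let $w$ be a non-negative weight function on the vertices of a graph. As in~\cite{RS}, an \emph{egg} is a pair $(X,Y)$ where $X$ is connected, the \emph{yolk} $Y\subseteq X$ is independent, and $2w(Y)\ge w(X)$. An \emph{extension} for a vertex set $U$ is an egg $(X,Y)$ such that $X$ meets $U$, while $Y$ is non-empty and avoids $U$. The next lemma is a form of the main step in~\cite{RS}.

\begin{lemma}\label{lem:egg}
Every non-empty connected weighted graph has an egg $(X,Y)$ with $Y\ne\emptyset$ such that $X$ meets every non-empty set $U$ that has no extension.
\end{lemma}
\begin{proof}
Among the eggs with non-empty yolk, choose one that maximizes $s=2w(Y)-w(X)$, and subject to this maximizes $|X|$. Suppose that $X$ misses $U$. Let $v_1\dots v_m$ be a shortest path from $N(X)$ to $U$. It is induced, it avoids $X$, only $v_1$ has a neighbor in $X$, and only $v_m$ lies in $U$. Let $O$ and $E$ be its vertices of odd and of even index.

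If $m$ is odd, then $w(O)-w(E)\le s$ by the choice of $s$, so $(X\cup O\cup E,\,Y\cup E)$ is an extension for $U$. If $m$ is even and $w(O)\ge w(E)$, then $(O\cup E,O)$ is an extension for $U$. In the remaining case, $(X\cup O\cup E,\,Y\cup E)$ contradicts the choice of $s$.
\end{proof}

For the rest of this section, $G$ has no near-clique minor, $k=\lceil(1+\eps)t\rceil$ and $r=t^{c/20}$.

\begin{lemma}\label{lem:frac}
Let $S\subseteq V(G)$ be small with $\alpha(G[S])\le r$, and let $\mc A$ be a clique model in $G-S$. There is a $(2r,t^{-c/3})$-dispersed random independent set $I\subseteq S$ with
\[\sum_{v\in S}\Big(\frac{1-\eps}{2k-d_{\mc A}(v)}-\PP(v\in I)\Big)^+=o(1).\]
\end{lemma}
\begin{proof}
Write $\mc A=\{A_1,\dots,A_a\}$, so that $a<t$. Define $y_0=0$ and $y_{j+1}(v)=(1+d_{\mc A}(v)y_j(v))/(2k)$. Then
\[\frac{1-2^{-j}}{2k-d_{\mc A}(v)}\le y_j(v)\le\frac1t.\]
Put $\eta_j=8^jt^{-c/2}$. It suffices to find, for each $j\le\lceil\log_2(1/\eps)\rceil$, a $(2r,\eta_j)$-dispersed random independent set $I_j$ with $\sum_v(y_j(v)-\PP(v\in I_j))^+=o(1)$. We start with $I_0=\emptyset$.

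Suppose that $I_j$ is given. By deleting vertices at random we may assume $\PP(v\in I_j)\le y_j(v)$. Dispersed distributions form a compact convex set. By the minimax theorem, it therefore suffices to find for each $w\colon S\to[0,1]$ a $(2r,\eta_{j+1})$-dispersed random independent set $I$ with
\begin{equation}\label{eq:goal}
\EE w(I)\ge\sum_vw(v)y_{j+1}(v)-o(1).
\end{equation}
Put $w=0$ outside $S$. Apply Lemma~\ref{lem:couple} to the distributions of the sets $I_j\cap N(A_i)$, and keep each covered vertex in only one of them. This gives disjoint random independent sets $J_i\subseteq S\cap N(A_i)$, each $(2r,\eta_j)$-dispersed, whose union $J$ satisfies
\begin{equation}\label{eq:J}
\EE w(J)\ge\sum_vw(v)d_{\mc A}(v)y_j(v)-o(t).
\end{equation}

\emph{A random partition into eggs.} Put $D=t/\Lambda_*^2$, $D'=t/\Lambda_*^5$, $p=\Lambda_*^{20}/t$ and $\beta=t^{-1+2c/3}$. We maintain disjoint eggs and a partition of the unused vertices of $S$ into \emph{cells}. Each cell has a list of \emph{live} eggs, which its parts inherit. Initially the eggs are $(A_i\cup J_i,J_i)$, and all of them are live in the single cell $S\setminus J$. While some cell $C$ has at least two vertices, perform the first applicable step below. Here $R$ is a $p$-sample of $C$.
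\begin{enumerate}[(1)]
\item If $G[C]$ is not $D$-dense, split $C$ along a violating partition and \emph{mark} the edges across it.
\item If the yolk $Y$ of a live egg has fewer than $D'$ neighbors in $C$, mark the edges between $Y$ and $C$, and remove the egg from the list of $C$.
\item Suppose that for some live egg $(X,Y)$, the graph $G[R]$ contains an extension for $N(Y)$ with probability at least $\beta$. Draw $R$ conditioned on this event, take such an extension $(X',Y')$, and replace the egg by $(X\cup X',Y\cup Y')$.
\item Otherwise, draw $R$ conditioned on the following event: $R$ is non-empty and connected, it meets $N(Y)$ for every live yolk $Y$, and it contains extensions for at most $4\beta t$ of these sets. Apply Lemma~\ref{lem:egg} to $G[R]$, and make the resulting egg live in what remains of $C$.
\end{enumerate}
At the end, every cell $\{v\}$ becomes an egg $(\{v\},\{v\})$.

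As long as $C$ has fewer than $t$ live eggs, the event in~(4) has probability at least $1/2$, by Lemma~\ref{lem:sample} and Markov's inequality. The new egg then touches all but at most $4\beta t$ of the live eggs. If a cell ever had $t$ live eggs, they would give a minor with at most $4\beta t^2\le t^{1+c}$ non-adjacent pairs. So every cell always has fewer than $t$ live eggs.

Step~(1) marks at most $D|S|\log_2|S|=o(t^2)$ edges in total. The cells from which a given egg is removed in~(2) are disjoint and have size at least $D$. So step~(2) marks at most $D'|S|^2/D=o(t^2)$ edges. Finally, the yolks have total weight at least $(w(S)+w(J))/2$, because the $i$-th initial egg has $2w(Y)-w(X)=w(J_i)$.

\emph{The independent set.} Give the initial eggs distinct random labels from $[k]$. Give each later egg a uniformly random label among those not used by the eggs live in its cell when it is created. Labels do not influence the partition. Given the partition, each egg has label $1$ with probability $1/k$, and two given eggs both have label $1$ with probability at most $1/(k\eps t)$.

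Let $I^\circ$ be the union of the yolks with label $1$. Every edge inside $I^\circ$ is marked. Indeed, such an edge joins two eggs, the older of which was not live where the younger was created. So either its ends were put in different cells by~(1), or it was marked by~(2).

Obtain $I$ from $I^\circ$ by deleting the ends of all edges inside $I^\circ$, except that $I=\emptyset$ if $|I^\circ|>2r$. The first operation deletes $o(1)$ vertices in expectation. Given that a particular egg has label $1$, the other yolks with label $1$ have expected total size at most $|S|/(\eps t)$. So the second operation deletes at most $\frac{|S|}k\cdot\frac{|S|}{\eps tr}=o(1)$ vertices in expectation. Together with~\eqref{eq:J}, this proves~\eqref{eq:goal}.

\emph{Dispersion.} Clearly $\PP(v\in I)\le1/k$. Let $|Q|\ge2$. We now reveal the label of each new egg just before its sample is drawn. Given the past, the sample in any step~(3) or~(4) contains a given set $Q'$ with probability at most $p^{|Q'|}/\beta$, and there are at most $|S|$ such steps.

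If $Q\subseteq I$, let $Q_1$ be the part of $Q$ that enters $I^\circ$ first, in a single step. For a fixed set $Q_1$ of size $m\ge2$, the probability that it enters $I^\circ$ in a single step is at most
\[\frac1k\Big(\sum_i\PP(Q_1\subseteq J_i)+|S|\frac{p^m}\beta\Big)\le\frac\lambda t(2\eta_j)^{m-1}.\]
The last bound also holds for $m=1$. The rest of $Q$ must enter during the next $2r$ steps~(3) and~(4) that concern label $1$, or as final single-vertex eggs. This has conditional probability at most $(2rp/\beta+1/(\eps t))^{|Q|-m}\le\eta_j^{|Q|-m}$. Summing over $Q_1$ gives $\PP(Q\subseteq I)\le\frac\lambda t(8\eta_j)^{|Q|-1}$.
\end{proof}

A piece cut from a long cycle-like graph has neighbors on two sides, and these need not belong to one clique minor. The next definition therefore allows two models.

\begin{definition}
A non-empty small set $S\subseteq V(G)$ is \emph{reducible} if there are clique models $\mc A_1,\mc A_2$ in $G-S$, possibly empty or overlapping, and a random partition $(S_0,S_1,S_2)$ of $S$ such that
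\begin{itemize}
\item $\PP(v\in S_0)\le\eps$ for every $v\in S$,
\item always $\e(S_1,S_2)\le t^{1.95}$, and
\item always, for $i\in\{1,2\}$, every $v\in S_i$ has at most $d_{\mc A_i}(v)+\eps t$ neighbors outside $S$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:extend}
Let $S$ be reducible and let $L$ assign lists of size $\lceil(2+20\eps)t\rceil$. Then every $L$-coloring of $G-S$ extends to $G$.
\end{lemma}
\begin{proof}
Let $d(v)\le(1+\eps)t$ be the number of neighbors of $v\in S$ outside $S$, and delete their colors from $L(v)$. Choose a maximal family of disjoint independent subsets of $S$ of size $\lceil r\rceil$, and let $S'$ be the rest of $S$. The family has at most $t^{1-c/20+o(1)}$ members, and $\alpha(G[S'])\le r$.

Independently for each color, give it to a random member of the family with probability $\eps$, as in~\cite{alon}, put it in reserve with probability $\eps$, and otherwise call it \emph{main}. By the Chernoff bound there is an outcome with the following properties. Every vertex of $S\setminus S'$ has a color in its list that was given to its member, so $S\setminus S'$ can be colored. Every $v\in S'$ has at least $\eps t/2$ reserved colors and a list $L'(v)$ of at least $(2+15\eps)t-d(v)$ main colors.

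Apply Lemma~\ref{lem:frac} to $S'$ with $\mc A_1$ and with $\mc A_2$. Draw the resulting sets $I_1,I_2$ and the partition independently. Obtain $I$ from $(I_1\cap S_1)\cup(I_2\cap S_2)$ by deleting the ends of all edges inside it. This deletes at most $2t^{1.95}(\lambda/t)^2=o(1)$ vertices in expectation. Hence, up to errors whose sum over all $v\in S'$ is $o(1)$,
\[\PP(v\in I)\ge\frac{(1-\eps)^2}{2k-d(v)+\eps t}\ge\frac1{|L'(v)|}.\]
By deleting vertices at random we may assume $\PP(v\in I)\le1/|L'(v)|$. Then $I$ is $(4r,4t^{-c/3})$-dispersed. Apply Lemma~\ref{lem:couple} to the distributions of the sets $\{v\in I:\alpha\in L'(v)\}$, one for each main color $\alpha$. Their expected sizes sum to $|S'|-o(t)$, so some outcome colors all but $o(t)$ vertices of $S'$. The remaining vertices are colored greedily with reserved colors.
\end{proof}

\section{Finding a reducible set}\label{sec:find}
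\begin{proposition}\label{prop:red}
Every non-empty $K_t$-minor-free graph of minimum degree at least $2t$ has a reducible set.
\end{proposition}

Throughout this section, $G$ is a counterexample. It is not small, since otherwise $V(G)$ would be reducible. We use three known results.

\begin{theorem}\label{thm:known}
Let $F$ be a $K_t$-minor-free graph with $N$ vertices, where $t$ is large.
\begin{enumerate}[(a)]
\item \textup{\cite{kostochka,thomason}} $\e(F)=O(t\sqrt\lambda N)$, and in particular $\e(F)\le t\lambda N$.
\item \textup{\cite{AST}} $F$ has a separation $(A_1,A_2)$ of order at most $t^{3/2}\sqrt N$ with $|A_1|,|A_2|\ge N/3$.
\item \textup{\cite[Theorem~3.2]{NP}} Disjoint sets $X,Y$ satisfy $\e(X,Y)\le O(t\sqrt{\lambda|X||Y|})+(t-2)(|X|+|Y|)$. In particular, $\e(X,Y)\le1.05t|X|$ if $|X|\ge\lambda^2|Y|$.
\end{enumerate}
\end{theorem}

A \emph{border} of $W\subseteq V(G)$ is a set $B$ of edges and of vertices outside $W$ such that every edge leaving $W$ is in $B$ or has an end in $B$. Let $\partial W$ be the least capacity of a border. We call $W$ a \emph{$\Lambda$-region} if $|W|\ge\Lambda(\partial W+t)$, and a \emph{small region} if moreover $2|W|\le t\Lambda_*$. A parameter $\Lambda$ is \emph{moderate} if $\lambda\le\Lambda\le\exp((\log\log t)^{O(1)})$. Thus $V(G)$ is a $\Lambda$-region for every moderate $\Lambda$.

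We first show that regions can be taken small. The construction of the minor in the next proof follows ideas from~\cite{PRS,KN}.

\begin{lemma}\label{lem:small}
Let $\Lambda$ be moderate. Every $2\Lambda$-region contains a $\Lambda$-region with at most $t\Lambda^{50}$ vertices. Every $\Lambda^2$-region $W$ contains at least $|W|/(t\Lambda^{52})$ disjoint such regions.
\end{lemma}
\begin{proof}
The second assertion follows from the first. As long as at most $|W|/\Lambda^2$ vertices have been removed from $W$, the rest is a $2\Lambda$-region.

Let $W$ be a $2\Lambda$-region and put $\psi(N)=(\frac12+\frac1{\log N})/\Lambda$. Choose $U\subseteq W$ and a border $B$ of $U$ such that $N:=|U|+|B_V|\ge t$ and $\|B\|+t\le\psi(N)N$, with $N$ minimum. Then $U$ is a $\Lambda$-region. Suppose that $N>t\Lambda^{50}$, and let $F=G[U\cup B_V]$.

Consider a separation $(A_1,A_2)$ of $F$ of order $s$ with $t\le|A_1|\le|A_2|<N$ and $|A_1|\le2N/3$. The sets $U\setminus A_2$ and $U\setminus A_1$ have borders of total capacity at most $\|B\|+2s$, whose vertices complete them to $A_1$ and $A_2$. Minimality gives $\|B\|+2s+2t>\sum_i\psi(|A_i|)|A_i|$, and hence
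\[2s+t>\frac{|A_1|}{3\Lambda\log^2N}.\]
By Theorem~\ref{thm:known}(b) we have $N<t^4$. It follows that $|N_F(A)|\ge|A|/\Lambda^4$ whenever $t\Lambda^5\le|A|\le N/2$.

For $Z\subseteq V(F)$ with $|Z|\le N/\Lambda^{12}$, let $P(Z)$ consist of $Z$ and all vertices whose ball of radius $\Lambda^7$ in $F-Z$ has at most $N/2$ vertices. This set increases with $Z$. Any two vertices outside it are at distance at most $2\Lambda^7$ in $F-Z$. We claim that $|P(Z)|\le3N/\Lambda^8$. By the expansion above, the ball of radius $\Lambda^5$ in $F-Z$ around any set of at least $2N/\Lambda^8$ vertices has more than $N/2$ vertices. If a ball around a set has more than $N/2$ vertices, then the ball around one half of the set has more than $N/4$, and adding $\Lambda^5$ to the radius restores the size. Repeated halving shows that any $2N/\Lambda^8$ vertices of $F-Z$ include one outside $P(Z)$. This proves the claim.

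At most $N/(2\lambda^2)$ vertices of $F$ have degree above $4t\lambda^3$. The degrees in $F$ of the other vertices sum to at least $1.9tN$. By Theorem~\ref{thm:known}(c), these other vertices span at least $0.4tN$ edges. Consequently, after deleting any $N/\lambda^4$ vertices from $F$, some vertex still has at least $t/2$ neighbors.

Put $\sigma=\lceil N/\Lambda^{20}\rceil$ and $\ell=\lceil8t\lambda^4\sigma/N\rceil$. We construct disjoint connected sets $X_1,\dots,X_{2t}$ and sets $M_i$ of $\sigma$ vertices with a neighbor in $X_i$, so that no vertex lies in more than $\ell$ of the sets $M_i$. At step $i$, let $Z=X_1\cup\dots\cup X_{i-1}$. At most $N/(4\lambda^4)$ vertices already lie in $\ell$ sets. By the previous paragraph, we can greedily choose at most $2\sigma/t+1$ vertices outside $P(Z)$ whose neighborhoods contain a suitable $M_i$. Next, greedily choose at most $3\lambda N/\sigma$ vertices outside $P(Z)$ that meet every earlier $M_j$ with $|M_j\setminus P(Z)|\ge\sigma/2$. Join all chosen vertices by shortest paths in $F-Z$ to form $X_i$. Throughout,
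\[|Z|\le2t\cdot3\Lambda^7\,(2\sigma/t+1+3\lambda N/\sigma)\le N/\Lambda^{12}.\]
At the end, at most $2\ell|P(Z)|/\sigma<t$ of the sets $M_j$ have more than half of their vertices in $P(Z)$. The other indices $j$ give a clique model of size at least $t$, a contradiction.
\end{proof}

We will use the following \emph{$(\omega,s)$-decomposition} of a graph $F$, where $\vv(F)\ge s\ge2\omega$. Start with the single \emph{bag} $V(F)$. Repeatedly replace a bag by sets $V',V''$ that have it as their union and satisfy
\[|V'|,|V''|\ge s\qquad\text{and}\qquad|V'\cap V''|+\gamma\,\e(V'\setminus V'',V''\setminus V')<\omega,\]
and call the edges counted here \emph{severed}. Suppose that the process ends with $M$ bags, and call a vertex \emph{shared} if it lies in more than one. Then:
\begin{itemize}
\item the bag sizes sum to at most $\vv(F)+\omega M$, and the numbers of shared vertices in the bags sum to at most $2\omega M$;
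\item the severed edges have capacity at most $\omega M$, and every other edge at an unshared vertex lies inside the bag of that vertex;
\item any two subsets of a bag of size at least $s$ are joined by a flow of value $\omega$ inside the bag.
\end{itemize}

Put $\kappa=\eps t/100$. A \emph{block} is a vertex set in which any two subsets of size at least $t/10$ are joined by a flow of value $\kappa$ inside the set. Its \emph{core} consists of its vertices with at least $t/2$ neighbors in it. The merging step in the next proof is modeled on the proof of Theorem~\ref{thm:known}(c) in~\cite{NP}.

\begin{lemma}\label{lem:blocks}
Let $\Lambda$ be moderate and let $W$ be a small $\Lambda^{40}$-region. There are $M\le|W|/(t\Lambda)$ blocks in $W$ and a set $X$ of at most $|W|/\Lambda$ vertices with the following properties. Every vertex of $W\setminus X$ lies in exactly one of the blocks, and in its core. The edges of $G[W\setminus X]$ between different blocks have capacity at most $\kappa M$.
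\end{lemma}
\begin{proof}
Let $B$ be a minimum border of $W$, and take a $(\kappa,t/10)$-decomposition of $G[W]$ with $M$ bags. Let $X$ consist of the shared vertices, the vertices with at least $1.4t$ neighbors in $B_V$, and the vertices incident with at least $\kappa$ edges that are severed or in $B$. There are at most $\lambda^2|B_V|$ vertices of the second kind, by Theorem~\ref{thm:known}(c), and $o(t)$ of the third kind. Every other vertex has at least $0.6t-\kappa$ neighbors in its bag. So it suffices to show that $M\le|W|/(t\Lambda)$. Suppose not; we find a reducible set.

At least $M/2$ bags have at most $8t\Lambda$ vertices, of which at most $12\kappa$ lie in $X$. Delete $X$ from such a bag, leaving minimum degree at least $t/2$. Divide the rest into single vertices and $(t/\Lambda^3)$-dense parts, with $o(t^2)$ edges between the parts. Some part $C_i$ then has at least $0.4t$ vertices. All but $o(t)$ of its vertices have at most $14\kappa$ neighbors outside $C_i\cup B_V$.

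Put $m=\lfloor t/\Lambda^{30}\rfloor$. Let $P_i$ be the set of vertices of $B_V$ with at least $m\lambda^2$ neighbors in $C_i$, and let $e_i=\e(C_i,B_V\setminus P_i)$. Partition $C_i$ randomly into $m$ \emph{connectors}. By Lemma~\ref{lem:sample} and a union bound, with probability at least $1-t^{-5}$ every connector is connected and dominates $P_i$. A vertex with $d<m\lambda^2$ neighbors in $C_i$ is adjacent to at least $d/(2\lambda^2)$ connectors in expectation. So we can also arrange that there are at least $e_i/(4\lambda^2)$ adjacencies between the connectors and $B_V\setminus P_i$.

Contract all connectors of all $C_i$. Their number exceeds $|B_V|$, so Theorem~\ref{thm:known}(a) shows that the average of $m|P_i|+e_i/(4\lambda^2)$ is at most $2t\lambda m$. Hence at least $M/4$ indices $i$ satisfy $|P_i|\le8t\lambda$ and $e_i=o(t^2)$. Call these indices \emph{active}. For each of them, all but $o(t)$ vertices of $C_i$ have at most $15\kappa$ neighbors outside $C_i\cup P_i$.

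We now form disjoint connected \emph{classes}, starting from the single vertices of $B_V$. Suppose that for some two classes, the number of active $i$ such that both meet $P_i$ is positive but less than $\Lambda^{34}$. Then merge them by means of an unused connector of such a $C_i$. An index ceases to be active once $m/2$ of its connectors are used. There are at most $|B_V|$ merges, so at least $M/8$ indices remain active at the end.

The \emph{loss} of $i$ is $|P_i|$ minus the number of classes meeting $P_i$. A merge increases fewer than $\Lambda^{34}$ losses of active indices, each by one. So some active index $j$ ends with loss at most $8\Lambda^{34}|B_V|/M=o(t)$. Every merge that uses a connector of $C_j$ increases the loss of $j$, so only $o(t)$ classes meet $C_j$.

Any two classes meeting $P_j$ both meet $P_i$ for at least $\Lambda^{34}-1$ other active indices $i$. For each active $i\ne j$ with $P_i\ne\emptyset$, add each unused connector of $C_i$ to a uniformly random class meeting $P_i$. Two given classes meeting $P_j$ then fail to touch with probability at most $\exp(-(\Lambda^{34}-1)m/(16t\lambda))\le t^{-3}$. So we may assume that they all touch. Those that avoid $C_j$ form a clique model $\mc A$, and every $v\in C_j$ has at most $d_{\mc A}(v)+o(t)$ neighbors in $P_j$. After deleting $o(t)$ vertices, $C_j$ becomes a reducible set $S$, with $S_1=S$. This is a contradiction.
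\end{proof}

\begin{corollary}\label{cor:join}
Let $\Lambda$ be moderate. Every small $\Lambda^{2400}$-region $W$ contains a family of disjoint $\Lambda$-regions $W_i$ with the following property. However we choose sets $T_i$ of at least $t/2$ vertices, each contained in a block in $W_i$, some block in $W$ has at least $t/10$ core vertices in $T_i$ for at least $\Lambda$ indices $i$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:blocks} with $\Lambda^{60}$. By Lemma~\ref{lem:small}, $W\setminus X$ contains at least $\Lambda^8M/2$ disjoint $\Lambda$-regions. Discard the at most $M$ regions in which the edges between different blocks have capacity at least $\kappa$. In a remaining region, the $M$ blocks cannot be divided into two groups that each contain $t/10$ vertices of $T_i$. So one of them contains at least $t/10$ vertices of $T_i$. The pigeonhole principle finishes the proof.
\end{proof}

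Next we find places where a linear number of branch sets can be made to touch. The recursion is a fractional version of the one used by Delcourt and Postle~\cite{DP}.

\begin{definition}
A \emph{$K$-hub in $W$} consists of a \emph{portal} $T$ of at least $t/2$ vertices, contained in a block in $W$, and a $\Lambda_*$-spread random set $X_v\subseteq W$ of load at most $K/t$ for each $v\in T$. We require that $X_v+v$ is always connected, and that for all $u,v\in T$, every outcome of $X_u+u$ touches every outcome of $X_v+v$.
\end{definition}

In a $g\times g$ array, a \emph{cross} is the union of a row and a column. Any two crosses intersect, and a random cross contains a given entry with probability at most $2/g$.

\begin{lemma}\label{lem:hub}
There is a constant $K=K(\eps)$ such that for every moderate $\Lambda$ there is a moderate $\Lambda'$ for which every $\Lambda'$-region contains a $K$-hub with $|T|\ge\Lambda t$.
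\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:small} and~\ref{lem:blocks}, every $2\lambda^{40}$-region contains a block $V'$ with $|V'|\le t\lambda^{2000}$ whose core $T$ has at least $t/2$ vertices. For $v\in T$ we build $X_v$ from random paths given by Lemma~\ref{lem:flow}(a). If $Y\subseteq T$ is not yet dominated, at least $t/4$ vertices of $V'$ have at least $t|Y|/(4|V'|)$ neighbors in $Y$. Add a random path in $V'$ from $N(v)$ to the set of these vertices. After at most $\lambda^{2002}$ paths, $T$ is dominated. This gives a $\lambda^{2003}$-hub.

Now suppose that every $\Lambda$-region contains a $K$-hub, where $K\le\lambda^{2003}$ and $\Lambda\ge4K$. Put $g=\lceil\sqrt K\rceil$. By Lemma~\ref{lem:small} and Corollary~\ref{cor:join}, every $2\Lambda^{2400}$-region contains a block $V'$ and at least $\Lambda$ such hubs in disjoint sets, each with at least $t/10$ portal vertices in the core of $V'$. Arrange $g^2$ of these hubs in an array. For $v$ in the core of $V'$, choose a random cross. For each hub of the cross, take a random path in $V'$ from $N(v)$ to its portal, together with the hub's set $X_u$ for the last vertex $u$ of the path. The union has load at most $4g/\kappa+2K/(gt)$. We obtain a $(1000\sqrt K/\eps)$-hub whose portal is the core of $V'$, of size at least $\Lambda t/10$.

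After $O(\log\log\log t)$ such steps, $K\le2(1000/\eps)^2$. Each step replaces $\Lambda$ by a fixed power, so $\Lambda$ stays moderate. Each step multiplies the spread parameter by $\lambda^{O(1)}$, so it stays below $\Lambda_*$. One more step, with $\Lambda$ increased as needed, gives the large portal.
\end{proof}

From now on, \emph{hub} means $K$-hub for this constant $K\ge1$.

\begin{lemma}\label{lem:linear}
There is a constant $q=q(\eps)$ such that for every moderate $\Lambda$ there is a moderate $\Lambda'$ for which every $\Lambda'$-region contains a small $\Lambda$-region $U$ with $\partial U\le qt$.
\end{lemma}
\begin{proof}
Put $g=\lceil16K\rceil$, $\omega=16gt$, $q=5\omega/t$ and $s=10\Lambda\omega$. By Lemma~\ref{lem:small}, it suffices to consider a small $\Lambda'$-region $W$. Let $B$ be a minimum border, and take an $(\omega,s)$-decomposition of $G[W\cup B_V]$ with bags $V_1,\dots,V_M$. Let $U_i$ be the set of unshared vertices in $V_i\cap W$. It has a border $B_i$ consisting of $V_i\setminus U_i$ and the incident edges that are severed or in $B$. We have $\sum_i\|B_i\|\le\partial W+4\omega M$.

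If $M\ge\partial W/\omega$, then some $B_i$ has capacity at most $5\omega$, and $U_i$ is as required. Otherwise $\sum_i(\partial U_i+t)\le6\,\partial W$ and $\sum_i|U_i|\ge|W|-\partial W$, so some $U_i$ is a $(\Lambda'/7)$-region. For suitable $\Lambda'$, Lemmas~\ref{lem:small} and~\ref{lem:hub} give $g^2$ hubs in disjoint subsets of $U_i$, with portals of size at least $s$. Any two portals are joined by a flow of value $\omega$ in $V_i$.

Arrange the hubs in an array, choose a random cross, and list its hubs in some order. Join consecutive portals by random paths, and add the sets $X_v$ at both ends of every path. The union is connected, any two outcomes touch, and the load is at most $4g/\omega+4K/(gt)\le1/(2t)$. Corollary~\ref{cor:pack} gives a $K_t$-minor, a contradiction.
\end{proof}

Put $h=\lceil2qt/\kappa\rceil+1$ and $\kappa'=\kappa/h^2$, so that $\kappa'/t$ is a positive constant. A \emph{chain} of length $L$ consists of sets $W_0\subseteq\dots\subseteq W_L$ inside a small region and, for each $i\ge1$, a hub in $W_i\setminus W_{i-1}$ with portal $T_i$. We require that $|T_i|\ge\lambda t$, and that for $1\le i<j$ there is a flow of value $\kappa'$ from $T_i$ to $T_j$ in $G[W_j\setminus W_{i-1}]$.

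\begin{lemma}\label{lem:chain}
For every constant $L$, there is a chain of length $L$ with $\partial W_i\le qt$ for all $i$.
\end{lemma}
\begin{proof}
We first show by induction on $L$ that, for some moderate $\Lambda$, every $\Lambda$-region contains the following: small regions $W_0\subseteq\dots\subseteq W_L$ with $\partial W_i\le qt$, and hubs in $W_0$ and in each $W_i\setminus W_{i-1}$, with portals $T_i$ of size at least $\lambda t$, such that $G[W_i]$ has a flow of value $\kappa$ from $T_i$ to $T_0$.

For $L=0$, use Lemmas~\ref{lem:linear} and~\ref{lem:hub}. For the induction step, let $W_L$ be a small $\Lambda^{2400}$-region with $\partial W_L\le qt$, where $\Lambda$ is the value for $L-1$. By Corollary~\ref{cor:join}, it contains two disjoint $\Lambda$-regions with such structures, whose innermost portals each have at least $t/10$ vertices in one block in $W_L$. Keep the first structure, and use the innermost hub of the second as the new hub.

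Call a triple $l<i<j$ \emph{good} if $G[W_j\setminus W_l]$ has a flow of value $\kappa'$ from $T_i$ to $T_j$. We claim that any $h$ indices above $l$ contain a pair that forms a good triple with $l$. Otherwise, choose a cut for each pair; together they have capacity less than $\kappa/2$. For each of the $h$ indices $i$, paths from $T_i$ to $T_0$ of total weight at least $\kappa/2$ avoid all these cuts. Stop them just before they enter $W_l$. Paths for different indices are then disjoint, so they enter $W_l$ through disjoint parts of a minimum border. This gives $h\kappa/2\le qt$, a contradiction.

By Ramsey's theorem, if the original length is large enough, there is a subsequence of length $L$ in which all triples are good. It is the required chain.
\end{proof}

It remains to route the neighbors of a middle part of a chain through many hubs. The use of Ramsey's theorem on a long linear decomposition is familiar from~\cite{BKMM}.

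\begin{proof}[Proof of Proposition~\ref{prop:red}]
We choose constants in the following order. Put $\nu_0=\lceil q/\eps^3\rceil$ and $\theta_\nu=(\eps^3/q)^\nu$ for $0\le\nu\le\nu_0$. Choose integers $g$ and $b$ with
\begin{equation}\label{eq:g}
\frac2g\Big(\frac{32}{\eps\theta_{\nu_0}}+3K+\frac{2t}{\kappa'}\Big)\le\frac{\eps^2}q\qquad\text{and}\qquad g^2e^{-b/4}\le\eps^2.
\end{equation}
Put $j_1=g^2b$, $j_2=j_1+\lceil1/\eps\rceil+1$, $n=j_1+j_2$ and $\xi=\eps^3/(10n)$. Let $L_0$ be a sufficiently large constant.

\emph{Step 1: a flow that almost fills the borders.} Take a very long chain from Lemma~\ref{lem:chain}. Obtain $G'$ from $G$ by deleting the edges of a minimum border of each $W_i$. Write $B_i=N_{G'}(W_i)$ and $\ov W_i=W_i\cup B_i$. The \emph{width} $\max_i|B_i|$ is at most $qt$.

Consider the index intervals $[i,i+L_0]$ with $i$ divisible by $L_0+1$. Suppose that for none of them does $G'[\ov W_{i+L_0}\setminus W_i]$ have a flow from $B_i$ to $B_{i+L_0}$ of value at least the width minus $\xi t$. In each interval take a minimum cut and delete its edges from $G'$. The near side of the cut is a set $W$ with $W_i\subseteq W\subseteq W_{i+L_0}$ whose neighbors in $G'$ all lie in the cut. These sets, together with the hubs of the indices $i$, form a new chain whose width is smaller by at least $\xi t$.

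This can happen at most $q/\xi$ times. So we obtain a chain of length $L_0$, a graph $G'$ missing $O(t^{1.9})$ edges of $G$, and a number $\omega$ such that $|B_i|\le\min\{qt,\omega+\xi t\}$ for all $i$ and there is a flow of value $\omega$ from $B_0$ to $B_{L_0}$ as above. Hubs, and the flows between portals, are still taken in $G$.

\emph{Step 2: making the chain homogeneous.} For $i<j$, consider flows in $G'$ whose paths start in $B_i$, continue inside $\ov W_j\setminus\ov W_i$, and end in the portal of a hub in $W_j\setminus W_i$. Let $\theta_\nu\sigma_\nu(i,j)$ be the largest value of such a flow in which each vertex of $B_i$ emits at most $\theta_\nu$. Then $0\le\sigma_\nu(i,j)\le qt$, and $\sigma_\nu(i,j)$ is non-decreasing in $\nu$.

By Ramsey's theorem, there are $n+1$ indices among whose pairs $|B_i\cap B_j|$ varies by at most $\xi t$ and each $\sigma_\nu(i,j)$ varies by at most $\eps^3t$. Renumber these indices $0,\dots,n$, but keep all hubs. Each \emph{layer} $W_{i+1}\setminus W_i$ now contains one or more hubs, any two of whose portals are joined by a flow of value $\kappa'$ inside the layer. Choose $\nu$ with $\sigma_{\nu+1}(0,n)\le\sigma_\nu(0,n)+\eps^3t$, and put $\sigma=\sigma_{\nu+1}(0,n)$ and $\theta=\theta_\nu$.

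A minimum cut for the flow problem defining $\sigma$ consists of a set $P\subseteq B_0$ and a set $Z$ of edges and of vertices of $\ov W_n\setminus\ov W_0$, where $\theta_{\nu+1}|P|+\|Z\|=\theta_{\nu+1}\sigma$. Thus
\[|P|\le\sigma\qquad\text{and}\qquad\|Z\|\le\eps^3\theta t.\]
Let $R$ be the set of vertices that can reach a portal in $G'[\ov W_n\setminus\ov W_0]-Z$, and let $R^+=R\cup P$. Every neighbor of $R$ in $G'[\ov W_n\setminus W_0]-Z$ lies in $R^+$.

By Step~1 there is a flow of value $\omega$ from $B_0$ to $B_n$ in $G'[\ov W_n\setminus W_0]$. Apply Lemma~\ref{lem:flow}(a) to it, or take the zero flow if $\omega<t/\lambda$. Every path meets every $B_i$. Discard the paths that meet some $B_i$ twice, which have weight at most $2(n+1)\xi t$, and the paths that meet $Z$. The remaining flow has value at least $|B_i|-2\eps^3t$ for every $i$. So it sends at least $|A|-2\eps^3t$ through any set $A\subseteq B_i$. A remaining path that meets $R^+$ starts in $P$. Let $\mu$ be the part of the flow that starts in $P$. Its value is at most $\sigma$, and therefore
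\begin{equation}\label{eq:few}
|B_i\cap R^+|\le\sigma+2\eps^3t\qquad\text{for all }i.
\end{equation}

For $i<n$, consider a flow attaining $\sigma_\nu(i,i+1)\ge\sigma-2\eps^3t$. Its paths that start outside $R^+$ meet $Z$, so $B_i\cap R^+$ emits at least $\theta(\sigma-3\eps^3t)$. By~\eqref{eq:few}, at least $\sigma-8\eps^3t$ vertices of $B_i\cap R^+$ emit at least $\theta/2$. Lemma~\ref{lem:flow}(b) gives a set $A_i\subseteq B_i\cap R^+$ with $|A_i|\ge\sigma-9\eps^3t$ and, for each $x\in A_i$, a random path $P_x$ to a portal in the layer $W_{i+1}\setminus W_i$. The sets $P_x-x$ lie in $\ov W_{i+1}\setminus\ov W_i$ and satisfy $\sum_{x\in A_i}\PP(v\in P_x-x)\le4/\theta$. Moreover,
\begin{equation}\label{eq:many}
\mu\text{ sends at least }\sigma-11\eps^3t\text{ through each }A_i.
\end{equation}

\emph{Step 3: the set $S$.} Start from $R\cap(W_{j_2}\setminus\ov W_{j_1})$. Delete the $o(t)$ vertices incident with at least $\eps^3t$ edges that lie in $Z$ or outside $G'$. Also delete the vertices that lie in two of the sets $B_i$ with $j_1<i<j_2$. Each of these lies in some $(B_i\cap B_{i+1})\setminus B_{j_1}$, so by Step~2 there are at most $n\xi t\le\eps^3t$ of them. Let $S$ be what remains. It is non-empty, because it contains all but $O(t)$ vertices of a portal.

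Choose $i$ with $j_1<i<j_2$ uniformly at random, and put
\[S_0=S\cap B_i,\qquad S_1=S\cap W_i,\qquad S_2=S\setminus\ov W_i.\]
Then $\PP(v\in S_0)\le\eps$, and $G'$ has no edge between $S_1$ and $S_2$. A $G'$-neighbor of $S_1$ in $B_{j_2}$ lies in $B_i\cap B_{j_2}$, and all but $\xi t$ vertices of that set lie in $B_{j_1}$. Likewise, a $G'$-neighbor of $S_2$ in $B_{j_1}$ lies in $B_{j_1}\cap B_i$, and all but $\xi t$ vertices of that set lie in $B_{j_2}$. Hence, for $l\in\{1,2\}$, every vertex of $S_l$ has at most $5\eps^3t$ neighbors in $G$ outside $S\cup(B_{j_l}\cap R^+)$.

If $\sigma<\eps t/4$, then $S$ is reducible with empty models, by~\eqref{eq:few}. Assume $\sigma\ge\eps t/4$. It now suffices to find, for each $l$, a clique model in $G-S$ with $\sigma-O(\eps^2t)$ members, each containing a vertex of $A_{j_l}$. Here and below the constants in $O(\eps^2)$ are absolute.

\emph{Step 4: the two models.} Draw a path $\pi$ from $\mu$, and let $\pi(i)$ be its unique vertex in $B_i$. For $l=1$, use the indices $0\le i<j_1$ and the part of $\pi$ up to $\pi(j_1)$. For $l=2$, use the indices $j_2\le i<n$ and the part of $\pi$ from $\pi(j_2)$ on. In both cases there are $g^2b$ indices, and the chosen part of $\pi$ avoids $S$ and contains $\pi(i)$ for each of them.

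By~\eqref{eq:many}, each event $\pi(i)\in A_i$ has probability $1-O(\eps^2)$. So with probability $1-O(\eps^2)$, it holds for $i=j_l$ and for at least nine tenths of the $g^2b$ indices. Divide these indices randomly into $g^2$ groups of size $b$. By Hoeffding's inequality and~\eqref{eq:g}, there is a division such that, with probability $1-O(\eps^2)$, we have $\pi(j_l)\in A_{j_l}$, and $\pi(i)\in A_i$ for more than half of the indices in every group. Fix this division and condition on this event. The path $\pi$ is then $O(q/\eps)$-spread, with load at most $(1+O(\eps^2))/\sigma$.

Arrange the groups in an array and choose a random cross. For every index $i$ in a group of the cross with $x:=\pi(i)\in A_i$, add the following sets to the chosen part of $\pi$. Add $P_x$, and add $X_v$ for the last vertex $v$ of $P_x$. If $v$ is not in the portal of the first hub of the layer $W_{i+1}\setminus W_i$, also add a random path inside the layer between the two portals, together with the sets $X_u$ at its two ends.

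The resulting random set $X$ is connected, avoids $S$, meets $A_{j_l}$, and is $t^{0.01}$-spread. Any two outcomes have a group in common, and within it a common index $i$ at which both made these additions. They therefore touch in the first hub of that layer.

Every vertex lies in at most one set $\ov W_{i+1}\setminus\ov W_i$ and in at most one layer, and each index is in the cross with probability at most $2/g$. So the additions contribute to the load at most
\[\frac2g\Big(\frac2\sigma\cdot\frac4\theta+\frac{3K}t+\frac2{\kappa'}\Big)\le\frac{\eps^2}{qt}\le\frac{\eps^2}\sigma,\]
by~\eqref{eq:g}. Corollary~\ref{cor:pack} gives a clique model consisting of $(1-O(\eps^2))\min\{\sigma,2t\}$ outcomes of $X$. Since $G$ has no $K_t$-minor, $\sigma\le2t$, and the model has $\sigma-O(\eps^2t)$ members. Thus $S$ is reducible, which is the final contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{thm:near} and~\ref{thm:upper}}\label{sec:final}
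\begin{proof}[Proof of Theorem~\ref{thm:near}]
We may assume that $\eps$ and $c$ are small, and it suffices to prove the statement with $20\eps$ in place of $\eps$. Suppose that $G$ has no near-clique minor and is not $L$-colorable for some assignment $L$ of lists of size $\lceil(2+20\eps)t\rceil$. Choose $G$ with as few vertices as possible. Then $G$ is $K_t$-minor-free and has minimum degree at least $2t$. By Proposition~\ref{prop:red} it has a reducible set $S$. By minimality $G-S$ is $L$-colorable, and Lemma~\ref{lem:extend} extends the coloring to $G$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Assume $c<1/2$ and put $t=\lceil(1+\eps)n\rceil$. We show that every graph $F$ with $t$ vertices and at most $t^{1+c/3}$ non-adjacent pairs has an $H$-minor. Theorem~\ref{thm:near} then gives $f_\ell(H)\le\lceil(2+\eps)t\rceil$, which suffices because $\eps$ is arbitrary.

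Delete from $F$ the $o(n)$ vertices with more than $n^{c/2}$ non-neighbors. Each remaining vertex has a common non-neighbor with at most $n^c$ others. So any $\eps n/2$ remaining vertices contain an edge whose ends together dominate the remaining graph. Only $o(n)$ vertices of $H$ have degree above $n^{1-2c/3}$. Give them disjoint such edges as branch sets. Map the other vertices of $H$ to single vertices, one at a time. At each step, the neighbors already placed exclude at most $n^{1-2c/3}n^{c/2}=o(n)$ vertices, while at least $\eps n-o(n)$ vertices are unused.
\end{proof}

For an arbitrary $n$-vertex graph $H$, take $t=\lceil(2+\eps)n\rceil$ and use a dominating edge for every vertex. This gives the bound $f_\ell(H)\le(4+o(1))n$ mentioned in the introduction.

\begin{thebibliography}{99}
\bibitem{alon} N.~Alon, Choice numbers of graphs: a probabilistic approach, \emph{Combin. Probab. Comput.} 1 (1992), 107--114.
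\bibitem{AST} N.~Alon, P.~Seymour and R.~Thomas, A separator theorem for nonplanar graphs, \emph{J. Amer. Math. Soc.} 3 (1990), 801--808.
\bibitem{BJW} J.~Bar\'at, G.~Joret and D.~R.~Wood, Disproof of the list Hadwiger conjecture, \emph{Electron. J. Combin.} 18 (2011), P232.
\bibitem{BKMM} T.~B\"ohme, K.~Kawarabayashi, J.~Maharry and B.~Mohar, Linear connectivity forces large complete bipartite minors, \emph{J. Combin. Theory Ser. B} 99 (2009), 557--582.
\bibitem{CGK} K.~Censor-Hillel, M.~Ghaffari and F.~Kuhn, A new perspective on vertex connectivity, \emph{Proc. SODA} 2014, 546--561.
\bibitem{DP} M.~Delcourt and L.~Postle, Reducing linear Hadwiger's conjecture to coloring small graphs, \emph{J. Amer. Math. Soc.} 38 (2025), 481--507.
\bibitem{DN} Z.~Dvo\v r\'ak and S.~Norin, Islands in minor-closed classes. I. Bounded treewidth and separators, arXiv:1710.02727.
\bibitem{FS} O.~Fischer and R.~Steiner, On the choosability of $H$-minor-free graphs, \emph{Combin. Probab. Comput.} 33 (2024), 129--142; arXiv:2304.04246.
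\bibitem{good} \emph{Good news for chordal partitions}, arXiv:2612.48669.
\bibitem{GX} Y.~Gu and R.~Xu, A shorter proof of the linear list Hadwiger conjecture, arXiv:2610.01946.
\bibitem{hadwiger} H.~Hadwiger, \"Uber eine Klassifikation der Streckenkomplexe, \emph{Vierteljschr. Naturforsch. Ges. Z\"urich} 88 (1943), 133--142.
\bibitem{kahn} J.~Kahn, A linear programming perspective on the Frankl--R\"odl--Pippenger theorem, \emph{Random Structures Algorithms} 8 (1996), 149--157.
\bibitem{kostochka} A.~V.~Kostochka, Lower bound of the Hadwiger number of graphs by their average degree, \emph{Combinatorica} 4 (1984), 307--316.
\bibitem{KN} M.~Krivelevich and R.~Nenadov, Complete minors in graphs without sparse cuts, \emph{Int. Math. Res. Not.} 2021, 8996--9015.
\bibitem{NP} S.~Norin and L.~Postle, Connectivity and choosability of graphs with no $K_t$ minor, \emph{J. Combin. Theory Ser. B} 158 (2023), 283--300; arXiv:2004.10367.
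\bibitem{NRTW} S.~Norin, B.~Reed, A.~Thomason and D.~R.~Wood, A lower bound on the average degree forcing a sparse minor, \emph{Electron. J. Combin.} 27 (2020), P2.4.
\bibitem{NS} S.~Norin and R.~Steiner, preprint proving the linear Hadwiger conjecture, 2026; see the account in~\cite{PW}.
\bibitem{NT} S.~Norin and J.~Turcotte, Limits of degeneracy for colouring graphs with forbidden minors, arXiv:2304.13715.
\bibitem{OAI1} OpenAI, A counterexample to Hadwiger's conjecture, preprint, 2026, \url{github.com/openai/math}.
\bibitem{OAI2} OpenAI, A linear list-coloring bound in terms of the Hadwiger number, preprint, 2026, \url{github.com/openai/math}.
\bibitem{PRS} S.~Plotkin, S.~Rao and W.~D.~Smith, Shallow excluded minors and improved graph decompositions, \emph{Proc. SODA} 1994, 462--470.
\bibitem{PW} L.~Postle and D.~R.~Wood, Every $K_{t+1}$-minor-free graph is $200t$-colourable, arXiv:2612.07294, version of December 7, 2026. A later version, with S.~Oum, has $30t$ in the title.
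\bibitem{RS} B.~Reed and P.~Seymour, Fractional colouring and Hadwiger's conjecture, \emph{J. Combin. Theory Ser. B} 74 (1998), 147--152.
\bibitem{steiner} R.~Steiner, Improved lower bound for the list chromatic number of graphs with no $K_t$ minor, \emph{Combin. Probab. Comput.} 31 (2022), 1070--1075.
\bibitem{thomason} A.~Thomason, An extremal function for contractions of graphs, \emph{Math. Proc. Cambridge Philos. Soc.} 95 (1984), 261--265.
\end{thebibliography}

\end{document}
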